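\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defin}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}

\title{\LARGE\textbf{Diffeomorphisms with Finitely Many Sinks\\ Are $\mathcal C^{1+\alpha}$-Dense}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Newhouse showed that having infinitely many sinks is a locally generic property. We prove that, in low H\"older regularity, it never holds on a whole neighborhood of a smooth map. For every dimension there is $\alpha>0$ such that every $\mathcal C^2$ diffeomorphism of a closed manifold is a $\mathcal C^{1+\alpha}$ limit of diffeomorphisms with finitely many attracting periodic orbits. No dissipation, domination or bound on recurrence is assumed.

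The statement is quantitative and local. A perturbation of size $\varepsilon$ erases all sinks except a number which is polynomial in $1/\varepsilon$, and it changes nothing outside their basins. The proof attaches to each sink a periodic family of convex bodies which measures both its basin and its distance to instability, and renormalizes inside these bodies.
\end{abstract}

\section{Introduction}

This paper is about the stability of the Newhouse phenomenon, the coexistence of infinitely many sinks. Let $f$ be a diffeomorphism of a closed manifold $\M$. A periodic orbit is \emph{attracting} if all points in some neighborhood converge to it. It is a \emph{sink} if all its multipliers have modulus less than one. A single sink survives every small perturbation. Must a map close to one with infinitely many sinks have infinitely many as well, or can they be removed?

Martens and Palmisano \cite{MP} measure the stability of an invariant set by the codimension of the manifold along which it persists. In unfoldings of homoclinic tangencies they find non-hyperbolic Cantor sets which persist in codimension one, and on each leaf of their lamination a map with infinitely many sinks accumulating on the Cantor set. They ask how abundant such maps are. The strongest conceivable form of abundance is codimension zero: an open set in which every map has infinitely many sinks, not necessarily the same ones.

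Many results come close to this. Infinitely many sinks occur for a residual subset of an open set of $\mathcal C^r$ diffeomorphisms, $r\geq2$, see \cite{N,PV}. For the $\mathcal C^{1+\alpha}$ topologies see \cite{Go}, and for the $\mathcal C^1$ topology in dimension at least three see \cite{BD}. In a generic unfolding these parameters have Hausdorff dimension at least $1/2$ \cite{BDS}, and infinitely many sinks can persist in codimension two \cite{BMP}. They occur on open sets of parameters for locally dense families of surface diffeomorphisms \cite{MT}, and for locally generic families in higher dimension \cite{Be}.

In the opposite direction, Palis \cite{Pa} conjectured that systems with finitely many attractors are dense. The first thing this requires is the density of systems with finitely many periodic attractors. Gorodetski and Kaloshin \cite{GK} obtained finiteness, for prevalent surface diffeomorphisms, of the sinks which stay near a given homoclinic contour and make a bounded number of loops. For the $\mathcal C^1$ topology on surfaces the density of hyperbolicity has been announced \cite{Sm}. We know of no earlier density result which covers all maps and all sinks in a topology finer than $\mathcal C^1$, in dimension at least two.

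Our main result is the following. For $1\le r<2$ we let $\Diff^r(\M)$ be the space of $\mathcal C^r$ diffeomorphisms which are $\mathcal C^r$ limits of smooth ones. We write $d_{1+\alpha}$ for the $\mathcal C^{1+\alpha}$ distance.

\paragraph{Theorem A.}
\emph{For every $d$ there are $\alpha,\nu>0$ with the following property. Let $f$ be a $\mathcal C^2$ diffeomorphism of a closed $d$-dimensional manifold $\M$. There is $C_f$ such that, for every $\varepsilon\in(0,1)$, some $\mathcal C^{1+\alpha}$ diffeomorphism $g$ with $d_{1+\alpha}(f,g)\le\varepsilon$ has at most $C_f\,\varepsilon^{-\nu}$ attracting periodic orbits.}

\emph{In particular, for $1\le r<1+\alpha$, the diffeomorphisms with finitely many attracting periodic orbits are dense in $\Diff^r(\M)$, and those with infinitely many sinks have empty interior.}

\bigskip

Theorem A follows from a local statement, in which one chooses the sinks to be erased.

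\paragraph{Theorem B.}
\emph{Let $f$ be a $\mathcal C^\infty$ diffeomorphism of $\M$ and let $\varepsilon\in(0,1)$. There is a set $\mathcal E$ of at most $C_f\,\varepsilon^{-\nu}$ sinks with the following property. Let $\mathcal S$ be any set of sinks disjoint from $\mathcal E$, and let $U$ be the union of their basins. Then there is a $\mathcal C^{1+\alpha}$ diffeomorphism $g$ such that}
\begin{itemize}
\item $d_{1+\alpha}(f,g)\le\varepsilon$,
\item \emph{$g=f$ and $Dg=Df$ on $\M\setminus U$,}
\item \emph{$g$ has no attracting periodic orbit in $U$.}
\end{itemize}
\emph{The constant $C_f$ is uniform on a $\mathcal C^2$ neighborhood of any $\mathcal C^2$ diffeomorphism.}

\bigskip

Both theorems are proved in Section \ref{sec:proofs}. The proof applies without change to the sinks contained in a compact subset of an open manifold, and thus to H\'enon maps. In the maps of \cite[Theorem C]{MP}, for example, one can erase all but finitely many of the sinks and keep the Collet--Eckmann Cantor set, together with the derivative along it.

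It is important to say what is not proved. Theorem A settles only the part of Palis' conjecture which concerns periodic attractors. The basin of an erased sink remains invariant, and it contains Lyapunov stable sets which are not attracting periodic orbits. The exponent $\alpha$ is very small, and $g$ is in general not $\mathcal C^2$. We make no claim about Lebesgue measure in a given smooth family.

\bigskip

The starting point of the proof is the argument of Pliss \cite{Pl}. Only finitely many sinks contract uniformly, and each of the others can be destabilized by Franks' lemma \cite{Fr}. There are two obstacles. First, Franks' lemma is a $\mathcal C^1$ tool: the H\"older cost of a perturbation depends on the size of its support, and basins are extremely thin. Second, destabilizing a sink creates new ones, possibly infinitely many.

We overcome the first obstacle with a nonlinear version of the invariant convex bodies used for the joint spectral radius \cite{RS,Pr}. It assigns a scale $\sigma_j$ to each point $x_j$ of the sink. The basin contains a ball of radius about $\sigma_j^2$ around $x_j$, and changes of size $\sigma_j$ in the derivatives destroy the contraction. These changes may have to vary from one period to the next. An inequality of Bochi \cite{Bo} turns this into a dichotomy for a fixed perturbation: the sink can be made either almost neutral or strongly stretching.

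For the second obstacle we arrange that every new sink is cheaper to destroy than the old one, and we repeat the construction. The idea of removing sinks by an infinite nested sequence of bifurcations goes back to \cite{BF,GvST}.

\paragraph{Question.}
How large can $\alpha$ be? Can one also obtain finitely many attractors of every kind? The latter requires perturbations which leave the basins.

\tableofcontents

\section{Preliminaries}

\subsection{Conventions}
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\rho(\cdot)$ for the spectral radius, and $\B(r)\subset\R^d$ for the closed ball of radius $r$ around $0$. Fix a smooth function $\chi:\R^d\to[0,1]$, supported in the open unit ball and equal to $1$ on $\B(1/2)$. The constants $C,K,K_0,K_1,\dots$ depend only on $d$. The value of $C$ may change from line to line.

Fix a finite atlas of $\M$, with bounded changes of coordinates, such that every point is the center of a unit ball in some chart. Given a periodic orbit $(x_j)_{j\in\Z/n}$ of a smooth diffeomorphism, choose a chart at each $x_j$ and translate it so that $x_j=0$. From the $j$-th chart to the next, the map has the form
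$$
A_j\circ\varphi_j,\qquad A_j\in GL(d,\R),\quad \varphi_j(0)=0,\quad D\varphi_j(0)=I.
$$
All our perturbations will be modifications of the maps $\varphi_j$.

\subsection{Matrices}

\begin{lem}\label{lem:matrices}
Let $P$ be a real $d\times d$ matrix.
\begin{itemize}
\item[(i)] If $0<\delta\le r\le2$ and $\rho(P)\le r-\delta$, then $\|P^l\|\le C(1+\|P\|)^{d-1}\delta^{-d}r^l$ for all $l\geq0$.
\item[(ii)] $\max_{\|\Delta\|\le s}|\tr P(I+\Delta)|\ge s\|P\|$.
\item[(iii)] If $|\tr P^l|\le a\le1$ for $1\le l\le d$, then $\rho(P)\le Ca^{1/d}$.
\end{itemize}
\end{lem}
\begin{proof}
For (i), use Cauchy's formula on $|z|=r$ and bound the resolvent by Cramer's rule. For (ii), take a unit vector $e$ and a unit covector $\xi$ with $\xi(Pe)=\|P\|$, and let $\Delta=\pm s\,e\otimes\xi$. For (iii), Newton's identities bound the non-leading coefficients of the characteristic polynomial by $Ca$.
\end{proof}

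The joint spectral radius of a bounded set $\mathcal Q$ of matrices is
$$
\mathcal R(\mathcal Q)=\lim_{l\to\infty}\sup\left\{\|Q_1\cdots Q_l\|^{1/l}\,\middle|\,Q_i\in\mathcal Q\right\}.
$$

\begin{theo}[{\cite[Theorem B]{Bo}}]\label{theo:Bochi}
There are $m_0$ and $C$, depending only on $d$, such that every bounded set $\mathcal Q$ of $d\times d$ matrices satisfies
$$
\mathcal R(\mathcal Q)\le C\max_{1\le l\le m_0}\ \sup_{Q_i\in\mathcal Q}\rho(Q_1\cdots Q_l)^{1/l}.
$$
\end{theo}

Throughout the paper, $\beta=1/(30d^2m_0)$.

\section{Tubes and fragile sinks}

In this section we show that a sink with a small basin is close to instability, at scales comparable with those of its basin.

\subsection{Tubes}

\begin{defin}
A \emph{tube} around a sink consists of numbers $\lambda_j>0$ and $0<\sigma_j\le1/10$, and compact convex sets $V_j=-V_j$, such that
\begin{itemize}
\item[$(T1)$] $\B(\lambda_j\sigma_j^2/2)\subset V_j\subset\B(\lambda_j\sigma_j)$,
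\item[$(T2)$] $A_j(I+\Delta)V_j\subset V_{j+1}$ whenever $\|\Delta\|\le\sigma_j$,
\item[$(T3)$] $\varphi_j$ is defined on $V_j$, and $\|D^2\varphi_j\|\le1/\lambda_j$ there.
\end{itemize}
\end{defin}

Let $\|\cdot\|_j$ be the norm with unit ball $V_j$. If $\|\Delta\|<\sigma_j$, then $(T2)$ also applies to $(1+t)(I+\Delta)$ for small $t>0$. Hence
\begin{equation}\label{eq:strict}
\|A_j(I+\Delta)v\|_{j+1}<\|v\|_j\qquad\text{for }v\neq0,\ \|\Delta\|<\sigma_j.
\end{equation}
By $(T1)$ and $(T3)$, for $0<\mu\le1$ and $v\in\mu V_j$,
\begin{equation}\label{eq:nonlinear}
\|D\varphi_j(v)-I\|\le\mu\sigma_j,\qquad \varphi_j(v)=(I+\Delta)v\ \text{ for some }\|\Delta\|\le\mu\sigma_j/2.
\end{equation}
The norms therefore decrease strictly along nonzero orbits, and $V_j$ lies in the basin of $x_j$ for the $n$-th iterate. In particular the sets $V_j$, viewed in $\M$, are pairwise disjoint, and tubes of different sinks are disjoint. We write $V=\bigcup V_j$.

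A \emph{perturbation} of the tube is a sequence $(\Delta_j)_{j\in\Z/n}$ with $\|\Delta_j\|\le\sigma_j$. Its \emph{return matrix} at $j$ is
$$
A_{j+n-1}(I+\Delta_{j+n-1})\cdots A_j(I+\Delta_j).
$$
By $(T1)$ and $(T2)$ this matrix has norm at most $2/\sigma_j$.

\begin{defin}
A tube is \emph{critical} if the set of all return matrices at $0$ has joint spectral radius at least $1$. A sink is \emph{$\sigma$-fragile} if it has a critical tube with
$$
\sigma_j\le\sigma\quad\text{and}\quad\lambda_j\ge\sigma_j^K\qquad\text{for all }j.
$$
\end{defin}

The large constant $K$ will be chosen in Section \ref{sec:step}.

\subsection{Invariant bodies}

For a compact convex set $B=-B$, let $r(B)=\max_{v\in B}|v|$ and
$$
[B]_\sigma=\conv\left\{(I+\Delta)v\,\middle|\,v\in B,\ \|\Delta\|\le\sigma\right\}.
$$
By considering $\pm v$ with $|v|=r(B)$, and then $\Delta=\sigma I$, we see that
\begin{equation}\label{eq:fat}
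[B]_\sigma\supset\B(\sigma r(B)),\qquad [B]_\sigma\supset(1+\sigma)B.
\end{equation}

\begin{lem}\label{lem:bodies}
Consider a sink, and numbers $\lambda_j>0$ and $0<\theta_j\le1/10$. There are compact convex sets $B_j=-B_j$ with $r_j=r(B_j)>0$, and $0<\gamma\le1$, such that
$$
A_j[B_j]_{\sigma_j}=\gamma B_{j+1},\qquad\text{where }\sigma_j=\min\{\theta_j,\ r_j/\lambda_j\}.
$$
Moreover $\gamma=1$, unless $\sigma_j=\theta_j$ for all $j$.
\end{lem}
\begin{proof}
Identify a compact convex set with its support function on the unit sphere. The \emph{mass} of an $n$-tuple of such sets is the sum of the integrals of these functions. By the Arzel\`a--Ascoli theorem, the $n$-tuples of symmetric sets of mass $1$ form a compact convex set $X$. For $B\in X$ and $t\geq0$ define
$$
(\Phi_tB)_{j+1}=A_j[B_j]_{\min\{\theta_j,\,t\,r(B_j)/\lambda_j\}},
$$
and let $\gamma=\gamma(B,t)$ be the mass of $\Phi_tB$. It is bounded and bounded away from zero. Given $T>0$, let $\pi:\R\to[0,T]$ be the nearest point projection. By Schauder's theorem, the continuous map
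$$
(B,t)\mapsto\left(\Phi_tB/\gamma,\ \pi(t+1-\gamma)\right)
$$
has a fixed point in $X\times[0,T]$. At this point $\Phi_tB=\gamma B$. The ratios $r(B_{j+1})/r(B_j)$ are therefore bounded independently of $T$, and all $r(B_j)$ have a positive lower bound independent of $T$. Choose $T$ so large that $T\,r(B_j)/\lambda_j\geq\theta_j$ for all $j$.

If $t=0$, then $\gamma\geq1$ and $A_{n-1}\cdots A_0B_0=\gamma^nB_0$, which is impossible for a sink. Hence either $0<t<T$ and $\gamma=1$, or $t=T$ and $\gamma\le1$. The sets $tB_j$ have the required properties.
\end{proof}

We call the index $j$ \emph{saturated} if $r_j\geq\lambda_j\theta_j$.

\begin{lem}\label{lem:bodiestotubes}
Let $0<u\le1$ be such that $\sigma_j'=ur_j/\lambda_j\le\theta_j$ for all $j$. Then the sets
$$
V_j=\conv\left(uB_j\cup\B(\lambda_j\sigma_j'^2/2)\right)\subset[B_j]_{\sigma_j}
$$
satisfy $(T1)$ and $(T2)$ with the numbers $\lambda_j,\sigma_j'$. If no index is saturated, $u=1$ and $(T3)$ holds, then they form a critical tube.
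\end{lem}
\begin{proof}
Property $(T1)$ is clear. We have $\sigma'_j\le\sigma_j$, and \eqref{eq:fat} gives $[V_j]_{\sigma_j'}\subset[uB_j]_{\sigma_j'}$. The matrix $A_j$ maps this set into $u\gamma B_{j+1}\subset V_{j+1}$, which proves $(T2)$. If no index is saturated then $\gamma=1$. For every $l$, the set $B_0$ is then the convex hull of its images under the products of $l$ return matrices. One of these products has norm at least $1$.
\end{proof}

\subsection{Most sinks are fragile}

\begin{prop}\label{prop:fragile}
Let $f$ be a smooth diffeomorphism of $\M$. For all small $\sigma$, at most $C_f\,\sigma^{-2d}$ sinks of $f$ are not $\sigma$-fragile. The constants are locally uniform in the $\mathcal C^2$ topology.
\end{prop}
\begin{proof}
There is $\lambda>0$ such that, for every periodic orbit, $\varphi_j$ is defined and satisfies $\|D^2\varphi_j\|\le1/\lambda$ on $\B(\lambda)$. Let $\sigma^K\le\lambda$, and apply Lemma \ref{lem:bodies} to a sink with $\lambda_j=\lambda$ and $\theta_j=\sigma$. If no index is saturated, the sink is $\sigma$-fragile. Otherwise, apply Lemma \ref{lem:bodiestotubes} with $u=\lambda\sigma/\max r_j$. The resulting tube contains a ball of radius $\lambda\sigma^2/2$. For different sinks these balls are disjoint.
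\end{proof}

\section{A dichotomy for critical tubes}

Criticality refers to products of different return matrices, whereas a diffeomorphism has only one derivative at each point. In this section we extract a single useful perturbation.

Fix a critical tube. List the indices as $j_1,\dots,j_n$ so that the numbers $s_k=\sigma_{j_k}$ are non-increasing. We assume that $s_1$ is smaller than a constant depending only on $d$. A \emph{$k$-perturbation} is a perturbation with $\Delta_j=0$ for $j\notin\{j_1,\dots,j_k\}$.

\begin{prop}\label{prop:dichotomy}
There is a level $k$ with the following property. Put $s=s_k$ and $J=\{j_1,\dots,j_k\}$, and shift the indices so that $j_k=0$. There is a $k$-perturbation $(\Delta_j)$, with $\|\Delta_j\|<\sigma_j$, whose return matrix $P$ at $0$ satisfies one of
\begin{itemize}
\item[$(W)$] $\rho(P)>\max\{s^2,(1+s^\beta)^{-k}\}$,
\item[$(S)$] $\Delta_0=0$ and $\|P\|>s^{-\beta}$.
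\end{itemize}
Moreover, if a perturbation $(\Delta'_j)$ agrees with $(\Delta_j)$ on $J$, and $\|\Delta_j'\|\le\mu\sigma_j$ for $j\notin J$ with $\mu\le1$, then its return matrix $P'$ at $0$ satisfies
\begin{equation}\label{eq:insensitive}
\|P'-P\|\le\mu/s.
\end{equation}
\end{prop}

The proof needs some preparation. Let $N_k$ be the largest norm, and $\rho_k$ the largest spectral radius, of the return matrix at $j_k$ of a $k$-perturbation. The spectral radius does not depend on the base point, so $\rho_k$ is non-decreasing in $k$. By Lemma \ref{lem:matrices}(ii),
\begin{equation}\label{eq:Nrho}
N_k\le2d\rho_k/s_k.
\end{equation}
Call the level $k$ \emph{active} if
$$
\rho_k>\max\{s_k^2,(1+s_k^\beta)^{-k}\}\qquad\text{or}\qquad N_k>2s_k^{-\beta},
$$
and \emph{crowded} if $k\geq s_k^{-1/4}$. By \eqref{eq:Nrho}, every active level has $\rho_k>s_k^2$. A crowded level has $(1+s_k^\beta)^{-k}\le s_k^2$, so it is active if and only if $\rho_k>s_k^2$. A level which is not crowded has $s_k<k^{-4}$, and so
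\begin{equation}\label{eq:sum}
\sum_{k\geq l,\ k\text{ not crowded}}s_k^{1/2}\le s_l^{1/8}\sum_{k\geq1} k^{-3/2}\le3s_l^{1/8}.
\end{equation}

\begin{lem}\label{lem:active}
Some level is active.
\end{lem}
\begin{proof}
Suppose not. Let $P_0$ be the unperturbed return matrix at $0$, and put $\delta=s_1^\beta/4$ and $r=1-\delta$. Since level $1$ is not active, $\rho(P_0)\le r-\delta$. By Lemma \ref{lem:matrices}(i), the unperturbed return matrix $P_{0,k}$ at $j_k$ satisfies
\begin{equation}\label{eq:powers}
\|P_{0,k}^l\|\le Cs_k^{-2d\beta}r^l.
\end{equation}
Consider the bounded set
$$
\mathcal Q=\left\{r^{-l}P_0^l(P-P_0)\,\middle|\,l\geq0,\ P\text{ a return matrix at }0\right\}.
$$

We estimate the trace of a product of $m\le dm_0$ elements of $\mathcal Q$. Let $\ell$ be the sum of their exponents $l$. Let $T_k$ be the trace obtained when, in each of the $m$ perturbations involved, we replace $\Delta_j$ by zero for $j\notin\{j_1,\dots,j_k\}$. Then $T_0=0$, and $T_n$ is the trace in question. Expanding the differences $P-P_0$ writes $T_k$ as $r^{-\ell}$ times a signed sum of $2^m$ traces. Each is the trace of a product of $\ell+m$ return matrices, at most $m$ of which are perturbed. After a cyclic permutation it is the trace of a product of $\ell+m$ return matrices \emph{at $j_k$}, at most $2m$ of which are perturbed.

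If $k$ is crowded, then $N_k\le2ds_k$ by \eqref{eq:Nrho}. Hence
$$
|T_k|\le2^md\,r^{-\ell}N_k^{\ell+m}\le Cs_1.
$$
For any $k$, we pass from $T_k$ to $T_{k-1}$ by removing the matrices $\Delta_{j_k}$ one at a time. In each resulting difference, one factor has norm at most $s_kN_k$, and the other perturbed factors have norm at most $N_k\le2s_k^{-\beta}$. The remaining factors form at most $2m$ powers of $P_{0,k}$, of total exponent at least $\ell-m$. By \eqref{eq:powers} and the choice of $\beta$,
$$
|T_k-T_{k-1}|\le Cs_k^{1-2m\beta-4dm\beta}\le s_k^{1/2}.
$$
Sum these inequalities, starting from the last crowded level, or from $0$ if there is none. By \eqref{eq:sum} we get $|T_n|\le Cs_1^{1/8}$.

Lemma \ref{lem:matrices}(iii) and Theorem \ref{theo:Bochi} now give
$$
\mathcal R(\mathcal Q)\le Cs_1^{1/(8dm_0)}<\delta/2.
$$
Finally, take $L$ return matrices at $0$, write each as $P_0+(P_i-P_0)$, and expand their product. A term with $m$ differences is $r^{L-m}$ times a product of $m$ elements of $\mathcal Q$ and one matrix $r^{-l}P_0^l$. So, with $C'$ independent of $L$,
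$$
\|P_L\cdots P_1\|\le C'\sum_m\binom Lm(\delta/2)^mr^{L-m}=C'(1-\delta/2)^L.
$$
This contradicts criticality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dichotomy}]
Let $k$ be the largest active level. Activity is defined by strict inequalities, so it is witnessed by a perturbation with $\|\Delta_j\|<\sigma_j$. This gives $(W)$ or, after removing $\Delta_0$, it gives $(S)$.

A level $l>k$ is not active, and $\rho_l\geq\rho_k>s_k^2\geq s_l^2$. Hence it is not crowded. Write $P=R(I+\Delta_0)$ and $P'=R'(I+\Delta_0)$, and let $\|\Delta\|\le s$. We pass from $R(I+\Delta)$ to $R'(I+\Delta)$ by inserting the matrices $\Delta'_{j_l}$, for $l>k$, in increasing order of $l$. Computed at $j_l$, the change in the trace is at most $d\mu s_lN_l\le\mu s_l^{1/2}$. By \eqref{eq:sum} and Lemma \ref{lem:matrices}(ii), $s\|R'-R\|\le3\mu s^{1/8}$. This implies \eqref{eq:insensitive}.
\end{proof}

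\section{The induction step}\label{sec:step}

In this section we replace a fragile sink by a system all of whose sinks are more fragile.

\begin{prop}\label{prop:step}
There are $K$, $\alpha$ and $\sigma_*$, depending only on $d$, with the following property. Let $V$ be the tube of a $\sigma$-fragile sink of a smooth diffeomorphism $g$, with $\sigma\le\sigma_*$. There is a smooth diffeomorphism $g'$, equal to $g$ outside a compact subset of the interior of $V$, such that
\begin{itemize}
\item[(i)] in the charts of the tube, $\|g'-g\|_{\mathcal C^{1+\alpha}}\le C\sigma^{\beta/4}\max_j\|A_j\|$,
\item[(ii)] $g'(V_j)\subset V_{j+1}$, all periodic orbits of $g'$ in $V$ are hyperbolic, and one of them is not a sink,
\item[(iii)] every sink of $g'$ in $V$ is $\sigma/2$-fragile, with a tube which is defined in translates of the same charts and lies in $\bigcup\frac12V_j$.
\end{itemize}
\end{prop}

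We use the notation $k,s,J,\Delta_j,P$ of Proposition \ref{prop:dichotomy}. Note that $\sigma_j\geq s$ for $j\in J$, and that $\|P\|\le2/s$. Put
$$
\delta=s^{16d+9},\qquad l_0=\left\lceil3\cdot4^{d+1}/\beta\right\rceil,\qquad m=(d+1)l_0+d.
$$
The constants $K_1,K_2,K_3,K$ are chosen in this order, and then $\sigma_*$ is taken small. Every modification below is compactly supported in the interior of $V_j$ and keeps $D\varphi_j$ close to $I$. It therefore yields a diffeomorphism, and does not change the image of $V_j$.

\subsection{Preparing the return map}

We first realize the perturbation $(\Delta_j)$. For $j\in J$ let $w_j=\lambda_j\sigma_j^2/4$, and replace $\varphi_j(v)$ by
\begin{equation}\label{eq:first}
\varphi_j(v)+\chi(v/w_j)\left((I+\Delta_j)v-\varphi_j(v)\right).
\end{equation}
The new map equals $I+\Delta_j$ on $\B(w_j/2)\supset\frac s8V_j$. By \eqref{eq:strict}, \eqref{eq:nonlinear} and convexity, the norms still decrease strictly along nonzero orbits.

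If $(W)$ holds and $\rho(P)<1-\delta$, define $\kappa$ and $c$ by
$$
\kappa=(1+c)^k=(1-\delta)/\rho(P).
$$
Then $\kappa\le s^{-2}$ and $c\le s^\beta$. In all other cases let $\kappa=1$ and $c=0$. If both $(W)$ and $(S)$ hold, we treat the sink under $(W)$. Put $Q=\kappa P$ and $\mu_1=s^{K_1}$. For $j\in J$, multiply the map \eqref{eq:first} by
\begin{equation}\label{eq:second}
1+c\,\chi\left(v/(\mu_1w_j)\right).
\end{equation}
The result equals $(1+c)(I+\Delta_j)$ on $\mu_1s^2V_j$. Let $G:V_0\to V_0$ be the new return map.

\begin{lem}\label{lem:prepared}
If $K_1$ is large enough, the following holds.
\begin{itemize}
\item[(i)] $G^l\to0$ uniformly on $V_0$, and $\|G^l(v)\|_0\le\|v\|_0/\mu_1$ for all $l\geq0$.
\item[(ii)] If $\mu\le\mu_1s^5$ and $v\in\mu V_0$, then the first $n$ iterates of $v$ lie in $\bigcup\mu_1s^3V_j$, and $\|DG(v)-Q\|\le\mu s^{-5}$.
\end{itemize}
\end{lem}
\begin{proof}
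One step multiplies the norm by at most $1+c$, and it can increase the norm only at points of $\mu_1V_j$ with $j\in J$. So $\bigcup2\mu_1V_j$ is forward invariant, and every orbit enters this set in bounded time, with decreasing norms.

Let $v\in2\mu_1V_0$. By \eqref{eq:nonlinear} and \eqref{eq:insensitive}, we have $G(v)=\kappa'P'v$ with $1\le\kappa'\le\kappa$ and $\|P'-P\|\le2\mu_1/s$. If $c=0$, then (i) is already clear. Otherwise $\rho(Q)=1-\delta$ and $\|Q\|\le2s^{-3}$. By Lemma \ref{lem:matrices}(i), the norm $|v|_*=\sup_{l\geq0}(1-\delta/2)^{-l}|Q^lv|$ satisfies
$$
|v|\le|v|_*\le E|v|,\qquad E=C(s^3\delta)^{-d}.
$$
For large $K_1$,
$$
|G(v)|_*\le\left(1-\delta/2+2E\mu_1s^{-3}\right)|v|_*\le(1-\delta/4)|v|_*,
$$
and $2E/s\le1/\mu_1$. Together with $(T1)$, this proves (i).

For (ii), during one period the orbit of $v$ stays in $\bigcup\kappa\mu V_j$. There the maps with index in $J$ are linear. By \eqref{eq:nonlinear} and \eqref{eq:insensitive}, $DG(v)=\kappa P'$ with $\|P'-P\|\le\kappa\mu/s$.
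\end{proof}

Fix $\mu=s^{K_2}$ with $\mu\le s^5\min\{\mu_1,\delta,s^{3m}\}$, and let $w=\mu\mu_1\lambda_0s^2/2$. The third modification is to precompose the map on $V_0$ with a diffeomorphism $\psi$ supported in $\B(w)\subset\mu\mu_1V_0$. The return map becomes
$$
H=G\circ\psi.
$$
A \emph{full orbit} is a sequence $(v_i)_{i\in\Z}$ in $V_0$ with $H(v_i)=v_{i+1}$. By Lemma \ref{lem:prepared}(i), the only infinite backward orbit of $G$ in $V_0$ is the origin. So every full orbit visits $\B(w)$ at arbitrarily large negative times, and each of its points is a $G$-iterate of a point of $\B(w)$. Hence all full orbits lie in $\mu V_0$.

\begin{defin}
Let $\theta=s^2$. A full orbit is \emph{amplifying} if there is no sequence $(b_i)_{i\geq0}$ in $[0,\theta]$ with $b_0=\theta$ and
\begin{equation}\label{eq:amplify}
b_{i+l}\geq b_i^2\,\|DH^l(v_i)\|\prod_{i<e<i+l}(1+b_e)\qquad\text{for all }i\geq0,\ l\geq1.
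\end{equation}
\end{defin}

By compactness, an amplifying orbit is detected by finitely many of these inequalities, and the property is open.

\begin{lem}\label{lem:psi}
One can choose $\psi$ with
\begin{equation}\label{eq:psi}
\|D\psi-I\|\le Cs^{\beta/2},\qquad\|D^2\psi\|\le s^{-K_3}/\lambda_0,
\end{equation}
such that all full orbits are amplifying, and every map $\mathcal C^1$-close to $H$ has a fixed point with a multiplier of modulus larger than $1$.
\end{lem}

We prove the lemma separately in the two cases of the dichotomy.

\subsection{The weak case}

Assume $(W)$, so that $1-\delta\le\rho(Q)<1$. Let $\psi(v)=(1+\delta'\chi(v/w))v$, where $\delta'\in[2\delta,3\delta]$ is such that $(1+\delta')Q$ is hyperbolic. Then \eqref{eq:psi} holds, and $0$ is a hyperbolic fixed point of $H$ with $\rho(DH(0))>1$.

Put $Q_1=Q/\rho(Q)$ and $p=\lceil s^{-5}\rceil$. On $\mu V_0$ we have $\|DH-Q_1\|\le C\delta s^{-3}$. Lemma \ref{lem:matrices}(i), with $r=1+1/p$, gives $\|Q_1^l\|\le E_1=Cs^{-8d}$ for $l\le p$. Expanding the product along a full orbit, we find for $l\le p$
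$$
\|DH^l(v_0)-Q_1^l\|\le E_1\left((1+CE_1\delta s^{-3})^p-1\right)\le Cs^{-16d-8}\delta\le1/2.
$$
Since $\|Q_1^l\|\geq1$, it follows that $\|DH^l(v_0)\|\geq1/2$. A solution of \eqref{eq:amplify} would have $b_l\geq s^4/2$ for $l\le p$, and then
$$
b_p\geq\tfrac12s^4(1+s^4/2)^{p-1}>\theta.
$$
Hence every full orbit is amplifying.

\subsection{The stretching case}

Assume $(S)$, so that $Q=P$ and $N=\|P\|\in(s^{-\beta},2/s]$. We insert a sawtooth, both of whose slopes produce strong growth.

Take a unit vector $e$ and a unit covector $\xi$ with $\xi(Pe)=N$. For $1\le l\le m$ and any choice of signs, the trace of a product of $l$ matrices $P(I\pm t\,e\otimes\xi)$ is a polynomial in $t$ of degree $l$, with leading coefficient $\pm N^l$. These polynomials have at most $C$ roots altogether. Choose $t\in[N^{-1/2}/2,N^{-1/2}]$ at distance at least $N^{-1/2}/C$ from all the roots. Then each such product satisfies
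\begin{equation}\label{eq:trace}
\left|\tr\prod P(I\pm t\,e\otimes\xi)\right|\geq(N^{1/2}/C)^l\geq2d\,s^{-\beta l/3}.
\end{equation}

Orbits will rarely meet the corners of the sawtooth, by the following lemma. It is proved in the Appendix.

\begin{lem}\label{lem:general}
There is $K_0$ such that the following holds for large $L$. Let $F:\B(1)\to\R^d$ be $L$-Lipschitz, and let $Y$ be a union of at most $L$ affine hyperplanes. There is a smooth map $\eta:\R^d\to\R^d$, supported in the open unit ball, with $\|\eta\|_{\mathcal C^1}\le1/L$ and $\|D^2\eta\|\le1$, with the following property. If $z_0,\dots,z_m\in\B(1/4)$ is an orbit segment of $(\id+\eta)\circ F$, then at most $d$ of the points $z_1,\dots,z_m$ are within $L^{-K_0}$ of $Y$.
\end{lem}

Rescale the chart so that $w=1$. Put $L=s^{-3m}$ and $\tau=L^{-K_0}$. Let $Z:\R\to[-1,1]$ be smooth and $1$-periodic, with $|Z'|\le1$ and $|Z''|\le C/\tau$, and with $Z'=\pm1$ at distance at least $\tau$ from $\frac12\Z$. Define
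$$
\psi_1(v)=v+ts^3\chi(v)\,Z\left(\xi(v)/s^3\right)e.
$$
Let $Y$ be the union of the hyperplanes $\{\xi=is^3/2\}$, $i\in\Z$, which meet $\B(1)$. Apply Lemma \ref{lem:general} to $F=G\circ\psi_1$, and set $\psi=\psi_1\circ(\id+\eta)$. In the original scale, \eqref{eq:psi} holds for a suitable $K_3$.

We first locate the full orbits. Since $\Delta_0=0$, property $(T2)$ with $\Delta=sI$ gives $\|G(v)\|_0\le\|v\|_0/(1+s)$ on $\mu V_0$. A full orbit therefore satisfies
$$
\sup_i\|v_i\|_0\le s^{-1}\sup_v\|\psi(v)-v\|_0.
$$
As $|\psi(v)-v|\le s^3$, property $(T1)$ gives $|v_i|\le2s$. The points $z_i=v_i+\eta(v_i)$ thus form an orbit of $(\id+\eta)\circ F$ in $\B(1/4)$.

Call $i$ \emph{bad} if $z_i$ is within $\tau$ of $Y$, and \emph{good} otherwise. At most $d$ of the indices $0,\dots,m-1$ are bad. For good $i$, the matrix $DH(v_i)$ is within $Cs^{3m-1}$ of one of the matrices $P(I\pm t\,e\otimes\xi)$, which have norm at most $3/s$. If $i,\dots,i+l-1$ are good and $l\le m$, then \eqref{eq:trace} gives
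\begin{equation}\label{eq:growth}
\|DH^l(v_i)\|\geq\rho(DH^l(v_i))\geq s^{-\beta l/3}.
\end{equation}
For every $i$, good or bad, $\|DH(v_i)\|\geq N/2\geq1$.

Suppose that $(b_i)$ solves \eqref{eq:amplify}. By the choice of $m$, there is a run of $l_0$ good indices which is preceded by at most $2d$ pieces, each of them a bad index or a good run. Across each piece, the final value of $b$ is at least the square of the initial one. At the end of the run we get
$$
b\geq\theta^{2\cdot4^d}s^{-\beta l_0/3}\geq1,
$$
a contradiction. So all full orbits are amplifying.

A fixed point of $H$ has only good indices, since $m>d$. By \eqref{eq:growth}, it has a multiplier of modulus larger than $1$. A map close to $H$ has a fixed point by Brouwer's theorem, and this point is close to a fixed point of $H$. The proof of Lemma \ref{lem:psi} is complete. \qed

\subsection{The new sinks are fragile}

Fix $\Lambda=\max\{1,\,8k\max_j\lambda_j/s\}$. By Lemma \ref{lem:prepared}(ii), the maximal invariant set in $V$ of the map constructed so far lies in $\bigcup\mu_1s^3V_j$. This set depends upper semicontinuously on the map. By the Kupka--Smale theorem, an arbitrarily $\mathcal C^2$-small perturbation inside $V$ makes all periodic orbits in $V$ hyperbolic. This defines $g'$, and we again write $H$ for its return map. If the last perturbation is small enough, all full orbits are still amplifying, the maximal invariant set lies in $\bigcup2\mu_1s^3V_j$, and Proposition \ref{prop:step}(ii) holds.

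Consider a sink of $g'$ in $V$. We apply Lemma \ref{lem:bodies} to it, with the following data $(\lambda',\theta')$ at a point which lies in $V_j$:
$$
(\lambda',\theta')=
\begin{cases}
(\lambda_0s^K,\ s^2)&\text{if }j=0,\\
(\Lambda,\ s/(8k))&\text{if }j\in J\setminus\{0\},\\
(\lambda_j/2,\ \sigma_j/2)&\text{if }j\notin J.
\end{cases}
$$
In each case $\theta'\le\sigma/2$ and $\lambda'\geq\theta'^K$. By Lemma \ref{lem:bodiestotubes}, it remains to show that no point is saturated, to locate the new tube, and to check $(T3)$.

\paragraph{Points in $V_0$.}
Let $(v_i)$ be the successive points of the sink in $V_0$. Let $r_i$ be the radii of their bodies, and let $\sigma_i'=\min\{\theta,r_i/\lambda'\}$. Since $\gamma\le1$, the two inclusions in \eqref{eq:fat} give
$$
r_{i+l}\geq\sigma_i'r_i\,\|DH^l(v_i)\|\prod_{i<e<i+l}(1+\sigma_e').
$$
Number the points so that $r_0$ is maximal, and suppose that $v_0$ is saturated. Then $b_i=\theta r_i/r_0$ satisfies $b_i\le\sigma_i'$ and $b_0=\theta$, and it solves \eqref{eq:amplify}. This is impossible. So no $v_i$ is saturated, and in particular $\gamma=1$.

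\paragraph{The other points.}
Now each body is exactly the image of the preceding enlarged body $[B]_{\sigma'}$. We follow the bodies for $n$ steps from $v_i$, and measure them in the old norms $\|\cdot\|_j$. We have $r_i<\lambda_0s^{K+2}$. After enlargement and multiplication by $D\psi$, this body lies in $8s^KV_0$.

At $j\notin J$, the enlargement and the derivative of $\varphi_j$ combine into a matrix within $\sigma_j$ of $I$, by \eqref{eq:nonlinear}. The norm therefore does not increase. At $j\in J\setminus\{0\}$, the enlargement multiplies the norm by at most $1+2\theta'/\sigma_j\le1+1/(4k)$, by $(T1)$. The linear maps at $j\in J$ contribute at most $\kappa\le s^{-2}$ in total. Hence every enlarged body over $V_j$ lies in $s^{K-3}V_j$. For $j\neq0$, its radius is at most $s^{K-3}\lambda_j\sigma_j<\lambda'\theta'$. So no point is saturated.

\paragraph{The nonlinearity.}
Take $K>\max\{K_1+6,K_3\}$. The new tube is contained in the translates of the enlarged bodies, and hence in $\bigcup\mu_1s^2V_j$. Before the Kupka--Smale perturbation, the map on $\mu_1s^2V_j$ is a linear map composed with $\psi$ if $j=0$. It is linear if $j\in J\setminus\{0\}$, and it is unchanged if $j\notin J$. The second derivatives which appear in $(T3)$ for the new sink are therefore at most
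$$
2s^{-K_3}/\lambda_0,\qquad 0,\qquad 10/(9\lambda_j),
$$
respectively. Each is strictly smaller than the corresponding $1/\lambda'$. So $(T3)$ holds for $g'$, simultaneously for all its sinks in $V$. This proves Proposition \ref{prop:step}(iii).

\subsection{The size of the perturbation}

The modification \eqref{eq:first} changes $\varphi_j$ by a map with first derivative at most $C\sigma_j$ and second derivative at most $C/(\lambda_j\sigma_j)$. For \eqref{eq:second} the two bounds are $Cs^\beta$ and $C/(\mu_1w_j)$. For $\psi$ they are given by \eqref{eq:psi}. Recall that $\lambda_j\geq\sigma_j^K\geq s^K$ for $j\in J$. Thus each of the three changes $h$ satisfies
$$
\|Dh\|\le Cu^{\beta/2},\qquad\|D^2h\|\le Cu^{-2K},
$$
where $u\le\sigma$ is $\sigma_j$ or $s$. Put $\alpha=\beta/(10K)$. By interpolation,
$$
\|h\|_{\mathcal C^{1+\alpha}}\le Cu^{(1-\alpha)\beta/2-2K\alpha}\le C\sigma^{\beta/4}.
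$$
The corresponding change in the diffeomorphism is $A_jh$. This proves (i), and Proposition \ref{prop:step} follows. \qed

\section{Erasing the sinks}\label{sec:proofs}

We now iterate the induction step.

\begin{proof}[Proof of Theorem B]
Take a small $\sigma\le\sigma_*$, and let $\mathcal E$ be the set of sinks which are not $\sigma$-fragile. The tubes of the sinks in $\mathcal S$ are the \emph{tubes of generation $1$}. Apply Proposition \ref{prop:step} to each of them. The tubes of the resulting sinks are the tubes of generation $2$, and so on. Each application involves a smooth diffeomorphism, namely $f$ modified in the finitely many ancestors of the tube in question. The tubes of generation $i$ are pairwise disjoint, and they belong to $2^{1-i}\sigma$-fragile sinks.

Let $g_i$ be obtained from $g_0=f$ by making all the modifications of generation at most $i$. Inside a component of a tube of generation $1$, they are all expressed in the same pair of charts. A sum of maps with disjoint compact supports has $\mathcal C^{1+\alpha}$ norm at most twice the supremum of their norms, and its derivative is the sum of their derivatives. As long as $\|Dg_{i-1}\|\le2\|Df\|$ in the charts, we get
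$$
d_{1+\alpha}(g_i,g_{i-1})\le C_f(2^{1-i}\sigma)^{\beta/4}.
$$
For small $\sigma$ this holds for all $i$, by induction. The maps $g_i$ converge to a $\mathcal C^{1+\alpha}$ diffeomorphism $g$ with $d_{1+\alpha}(f,g)\le C_f\sigma^{\beta/4}$. Take $\sigma$ to be a small multiple of $\varepsilon^{4/\beta}$. Proposition \ref{prop:fragile} then gives the bound on $\mathcal E$, with $\nu=8d/\beta$.

Outside the tubes of generation $i+1$ we have $g=g_i$ and $Dg=Dg_i$. In particular, $g=f$ and $Dg=Df$ outside $U$. Every tube is forward invariant under $g$, so it contains each periodic orbit which meets it.

Let $O\subset U$ be a periodic orbit of $g$. It lies in a tube of generation $1$, because the only periodic orbits of $f$ in $U$ are the sinks in $\mathcal S$. There are two cases.

Suppose that $O$ lies in a tube of generation $i$, and in no tube of generation $i+1$. Then it is a periodic orbit of $g_i$ with the same multipliers. It is hyperbolic and it is not a sink, so it is not attracting.

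Suppose that $O$ lies in a tube of every generation. By Proposition \ref{prop:step}(iii), the diameters of the components of these tubes tend to zero. By Proposition \ref{prop:step}(ii), the tube of generation $i$ contains a periodic orbit $O_i$ of $g_i$ which is not a sink. The orbit $O_i$ avoids the tubes of generation $i+1$, since these lie in basins of sinks of $g_i$. It is therefore a periodic orbit of $g$, different from $O$. The orbits $O_i$ converge to $O$, so $O$ is not attracting.
\end{proof}

\begin{proof}[Proof of Theorem A]
By the Kupka--Smale theorem, we may replace $f$ by an arbitrarily $\mathcal C^2$-close smooth diffeomorphism whose periodic orbits are all hyperbolic. Apply Theorem B with $\varepsilon/2$, taking for $\mathcal S$ all the sinks outside $\mathcal E$. An attracting periodic orbit of $g$ lies outside $U$. It is then a hyperbolic periodic orbit of $f$ with the same multipliers, and so it belongs to $\mathcal E$. Finally, $g\in\Diff^r(\M)$ for $r<1+\alpha$, and smooth diffeomorphisms are dense in this space.
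\end{proof}

\section{Appendix}

We prove Lemma \ref{lem:general}. The map $\eta$ is chosen at random. As in \cite{KH}, orbit segments with a close return are treated separately.

\begin{proof}[Proof of Lemma \ref{lem:general}]
Extend $F$ to an $L$-Lipschitz map of $\R^d$. Put
$$
q=(d+1)(2m+3d+1)+1,\qquad\ell_1=1/L,\qquad\ell_{i+1}=\ell_i^q,\qquad K_0=q^{m^2},
$$
so that $L^{-K_0}=\ell_{m^2+1}$. Let $\eta=\sum_{i=1}^{m^2}\eta_i$, where
$$
\eta_i(y)=\ell_i^3\sum_x\omega_{i,x}\,\chi\left(10(y-x)/\ell_i\right).
$$
Here $x$ runs over a maximal $\ell_i/20$-separated subset of $\B(1/2)$, and the vectors $\omega_{i,x}$ are independent and uniformly distributed in $\B(1)$. For large $L$, the required bounds on $\eta$ always hold, and $(\id+\eta)\circ F$ is $2L$-Lipschitz.

Suppose that a segment $z_0,\dots,z_m$ violates the conclusion. There is $i\le m^2$ such that no distance between two of the points $z_1,\dots,z_m$ lies in $(\ell_{i+1},\ell_i]$. Let $b$ be the first index such that $|z_b-z_a|\le\ell_{i+1}$ for some $1\le a<b$, and put $b=m+1$ if there is none. The points $z_1,\dots,z_{b-1}$ are $\ell_i$-separated. Either $d+1$ of them are within $\ell_{i+1}$ of $Y$, or some $z_e$ with $e\geq b$ is. In the second case the segment is almost periodic from time $a$ on. Then one of $z_a,\dots,z_{b-1}$ is within $(m+1)(2L)^m\ell_{i+1}$ of $Y$.

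Fix a maximal $\ell_{i+1}$-separated subset $X_i$ of $\B(1/4)$, and put $h=L^{2m}\ell_{i+1}$, which is much smaller than $\ell_i$. Replace the starting point, which is $z_0$ in the first case and $z_a$ in the second, by a nearest point of $X_i$. We obtain an orbit segment $z'_0,\dots,z'_p$ in $\B(1/3)$, with $z_0'\in X_i$ and $p\le m$, such that $z'_1,\dots,z'_p$ are $\ell_i/3$-separated and one of the following holds:
\begin{itemize}
\item[(a)] $d+1$ of the points $z'_1,\dots,z'_p$ are within $h$ of $Y$,
\item[(b)] $|z_p'-z_0'|\le h$, and one of $z_0',\dots,z_{p-1}'$ is within $h$ of $Y$.
\end{itemize}

We bound the probability that such a segment exists. Fix $i$ and $z_0'$, and condition on all $\eta_{i'}$ with $i'\neq i$. Reveal the vectors $\omega_{i,x}$ as the orbit needs them. On the event in question, the points $y_e=F(z'_{e-1})$ lie in $\B(1/2)$ and are $\ell_i/4$-separated. At each step, therefore, some vector which has not yet been revealed enters $\eta_i(y_e)$ with coefficient $\ell_i^3$. The conditional density of $z'_e=y_e+\eta(y_e)$ is at most $C\ell_i^{-3d}$.

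The $h$-neighborhood of $Y$ in $\B(1)$ has volume at most $CLh$. The set $X_i$ has at most $C\ell_{i+1}^{-d}$ points, and at most $CLh\,\ell_{i+1}^{-d}$ of them lie in this neighborhood. Summing over $z_0'$, and over the possible times, bounds the probability of (a) or (b) by
$$
C\ell_{i+1}^{-d}\left(Lh\,\ell_i^{-3d}\right)^{d+1}\le C\ell_{i+1}\,\ell_i^{-(d+1)(2m+3d+1)}=C\ell_i.
$$
For large $L$, the sum over $i$ is less than $1$. Hence some choice of $\eta$ has no violating segment.
\end{proof}

\end{document}
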